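\documentclass[12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm,dsfont}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cB}{\mathcal B}
\newcommand{\One}{\mathds 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\cov}{Cov}
\DeclareMathOperator{\var}{Var}
\allowdisplaybreaks

\begin{document}

\title[Decay of correlations in the Kob--Andersen model]{Diffusive decay of correlations in the Kob--Andersen model and other kinetically constrained lattice gases}
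\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In the Kob--Andersen model a particle may jump only if it has enough empty neighbors, both before and after the jump. Although this slows the dynamics down enormously, equilibrium correlations are expected to behave at long times like the heat kernel. The known upper bound is $1/t$ up to logarithms. We prove the prediction in every dimension and at every density: the space-time covariance of two local observables is a multiple of the heat kernel with the Green--Kubo diffusion coefficient, up to an error $o(t^{-d/2})$ uniform in space. The same holds for all noncooperative models, and for one-sided models in dimension $1$ at low density.
\end{abstract}

\maketitle

\section{Introduction}

The Kob--Andersen (KA) model \cite{KA} is the standard example of a kinetically constrained lattice gas (KCLG). Its equilibrium measure is a product, but a particle surrounded by too many others cannot move. The model is \emph{cooperative}: no finite group of vacancies can travel without help, and freeing one particle may require rearranging a very large region.

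How fast does such a system forget its initial state? For a diffusive lattice gas one expects the covariance between $\eta_0(0)$ and $\eta_t(x)$ to be asymptotically a Gaussian in $x$, of height proportional to $t^{-d/2}$ \cite{Spohn}. For a KCLG this is far from obvious, since rare dense regions could keep their memory for much longer.

Several signs of diffusive behavior are known for the KA model at all densities. It is ergodic \cite{TBF}, its relaxation time in a box with reservoirs is quadratic in the side length \cite{CMRT,MST}, and its self-diffusion and diffusion coefficients are positive \cite{BT,Sha23}. On time correlations in infinite volume, the best result we know of is due to Cancrini, Martinelli, Roberto and Toninelli \cite{CMRT}, who bound the density autocorrelation of the planar model by $1/t$ times a power of $\log t$. Obtaining the predicted asymptotics has remained open, see the questions in \cite{Sha23}.

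More is known without constraints. Janvresse, Landim, Quastel and Yau \cite{JLQY} found the exact $t^{-d/2}$ asymptotics of the variance for zero-range processes. Gu and Yang \cite{GY} did so for non-gradient exclusion processes with rates bounded below; see also \cite{BZ,CCR}. These works rely on functional inequalities in closed boxes, or on comparison with simple exclusion. Both fail in the presence of blocked configurations.

Our starting point is an idea from Shapira's study of one-dimensional KCLGs \cite{Sha26}. To perform a forbidden exchange, he finds free space by the pigeonhole principle, pushes the obstructing particles towards it, makes the exchange, and winds the path back. The price is the number of possible obstructions. It must be beaten by their probability, which restricts the argument to low densities. We run this construction in $\Z^d$ on large blocks, with the rare blocks that cannot be rearranged playing the role of particles. It then applies to the KA model at every density. The rest of the paper shows that such a path alone determines the asymptotics of correlations. No spectral gap or logarithmic Sobolev inequality is needed.

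Section \ref{sec:results} contains the definitions and the results. The paths are constructed in Section \ref{sec:KA} for the KA model and in Section \ref{sec:other} for the other models. In Section \ref{sec:upper} we prove an upper bound of order $t^{-d/2}$, and in Section \ref{sec:limit} we identify the limit. Section \ref{sec:remark} is a short remark on the scope of the result.

\section{Setting and main results}\label{sec:results}

Let $\Omega=\{0,1\}^{\Z^d}$. We write $|\cdot|$ for the supremum norm, $\Lambda_L=\{x\in\Z^d:|x|\le L\}$, and $\tau_xf(\eta)=f(\eta(x+\cdot))$. The configuration $\eta^{x,y}$ is $\eta$ with the values at $x$ and $y$ exchanged, and $\nabla_{x,y}f(\eta)=f(\eta^{x,y})-f(\eta)$.

\begin{defn}
A KCLG is the Markov process on $\Omega$ generated by $\cL f=\sum_b c_b\nabla_bf$, where $b$ runs over the nearest-neighbor edges and the rates $c_b:\Omega\to[0,\infty)$ satisfy:
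\begin{enumerate}
\item $c_{x+b}=\tau_xc_b$.
\item For some fixed $r$, the rate $c_b$ depends only on the set $N_b$ of sites within distance $r$ of $b$. It does not depend on the two endpoints of $b$.
\item Emptying a site does not decrease $c_b$.
\end{enumerate}
\end{defn}

\begin{defn}
Let $2\le\kappa\le d$. In the \emph{KA model} with parameter $\kappa$, the rate $c_{x,y}$ is $1$ if each of $x$ and $y$ has at least $\kappa-1$ empty neighbors outside $\{x,y\}$, and $0$ otherwise.
\end{defn}

\begin{description}
\item[Terminology] An exchange is \emph{legal} if its rate is positive. Two configurations are \emph{connected in} a box $B$ if they are joined by exchanges inside $B$ which are legal when all sites outside $B$ are filled. By monotonicity, these exchanges are then legal whatever the configuration outside $B$.
\end{description}

Fix $q\in(0,1)$, let $\mu$ be the product measure with particle density $\rho=1-q$, and set $\chi=q(1-q)$. The semigroup $P_t=e^{t\cL}$ is self-adjoint in $L^2(\mu)$, with Dirichlet form
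\[
\cD(u)=\sum_b\cD_b(u),\qquad \cD_b(u)=\tfrac12\mu\left[c_b(\nabla_bu)^2\right].
\]
The \emph{diffusion matrix} is the symmetric matrix $D$ given by the Green--Kubo formula in its variational form \cite[Proposition II.2.2]{Spohn}:
\begin{equation}\label{eq:GK}
a\cdot Da=\frac1{2\chi}\inf_{g\text{ local}}\sum_{i=1}^d\mu\Big[c_{0,e_i}\Big(a_i(\eta(0)-\eta(e_i))+\sum_x\nabla_{0,e_i}\tau_xg\Big)^2\Big].
\end{equation}
When $D$ is invertible, the associated heat kernel is
\[
p_t(x)=\frac{\exp(-x\cdot D^{-1}x/4t)}{(4\pi t)^{d/2}\sqrt{\det D}}.
\]
For a local function $f$, let $\dot f=\chi^{-1}\sum_x\cov(f,\eta(x))$. This is the derivative of $\mu[f]$ with respect to $\rho$.

Here is our main result.

\begin{thm}\label{thm:KA}
Consider the KA model with $2\le\kappa\le d$ and $q\in(0,1)$. Then $D$ is positive definite, and for all local functions $f,g$, as $t\to\infty$,
\begin{equation}\label{eq:main}
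\sup_{x\in\Z^d}\left|\cov(\tau_xg,P_tf)-\chi\dot f\dot g\,p_t(x)\right|=o(t^{-d/2}).
\end{equation}
\end{thm}

For the KA model $D$ is a scalar, by symmetry. In particular, the stationary process satisfies
\[
\cov(\eta_0(0),\eta_t(0))\sim\frac{q(1-q)}{(4\pi Dt)^{d/2}},\qquad
\var(P_tf)=\frac{q(1-q)\dot f^{\,2}+o(1)}{(8\pi Dt)^{d/2}}.
\]

The proof uses only one feature of the model.

\begin{defn}\label{def:exchange}
Let $\beta=8(d+1)(d+3)$. A KCLG has the \emph{exchange property} at $q$ if there is a constant $C$ such that the following holds. For every $i\le d$ and $R\ge1$ there is an event $G_{i,R}$, depending only on the sites of $\Lambda_R$, with
\[
\mu[G_{i,R}^c]\le CR^{-\beta},\qquad
\mu\left[\One_{G_{i,R}}(\nabla_{0,e_i}u)^2\right]\le CR\sum_{b\subset\Lambda_R}\cD_b(u)\quad\text{for all }u\in L^2(\mu).
\]
\end{defn}

Only large $R$ matter, since for bounded $R$ we may take $G_{i,R}=\emptyset$.

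\begin{thm}\label{thm:general}
If a KCLG has the exchange property at $q$, then $D$ is positive definite and \eqref{eq:main} holds.
\end{thm}

\begin{prop}\label{prop:models}
The exchange property holds for:
\begin{enumerate}
\item the KA model, for all $2\le\kappa\le d$ and all $q\in(0,1)$;
\item every noncooperative model in the sense of \cite{Sha24}, for all $d\ge1$ and all $q\in(0,1)$;
\item every one-sided model in dimension $1$ in the sense of \cite{Sha26}, for $q$ above some $q_0<1$.
\end{enumerate}
\end{prop}

The last two classes are recalled in Section \ref{sec:other}. Theorem \ref{thm:KA} follows from Theorem \ref{thm:general} and part 1 of the proposition.

\section{The Kob--Andersen model}\label{sec:KA}

In this section we prove part 1 of Proposition \ref{prop:models}. An exchange that is legal for $\kappa=d$ is legal for every smaller $\kappa$, so we take $\kappa=d$. For the purpose of induction we also allow $\kappa=d=1$, where there is no constraint.

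\subsection{Frames}

Frames were introduced by Toninelli, Biroli and Fisher \cite{TBF}. This subsection is a self-contained variant of their argument. All boxes have sides at least $3$.

\begin{defn}
The \emph{frame} of $B=\prod_i[1,\ell_i]$ is $\{x\in B:\min_ix_i\le2\}$, and similarly for translates of $B$. A configuration in $B$ is \emph{framed} if the frame is empty, and \emph{frameable} if it is connected in $B$ to a framed configuration.

For $d\ge2$, cut $B$ into slices orthogonal to a coordinate axis. A configuration is \emph{layered} along this axis if two consecutive slices are empty and every slice is frameable for the model in dimension $d-1$.
\end{defn}

\begin{lem}\label{lem:frames}
Frameable configurations with the same number of particles are connected in $B$. If $d\ge2$, layered configurations are frameable.
\end{lem}

\begin{proof}
The case $d=1$ is clear. Let $d\ge2$, assume the lemma in dimension $d-1$, and say that the axis is $e_d$. The possible particle numbers of a frameable slice are $0,\dots,m$, where $m=\prod_{i<d}(\ell_i-2)$.

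In a slice adjacent to an empty slice, each site has one additional empty neighbor, so all moves of the $(d-1)$-dimensional model are legal. If its content is frameable, we can therefore replace it by any frameable content with the same number of particles.

Now consider two frameable slices separated by one or more empty slices. Suppose that the first contains a particle and the second has fewer than $m$. Rearrange both to be framed, with the site $z=(3,\dots,3)$ filled in the first and empty in the second. The $d-1$ sites $z-e_i$ are empty in both slices and in those between them. Hence the particle can travel along the column of $z$ to the second slice. Repeating this, we can give the two slices any frameable contents with the same total number of particles.

In particular, if slices $j$ and $j+1$ are empty, a frameable content can be moved from slice $j+2$ to slice $j$, and back. So in a layered configuration the pair of empty slices can be placed anywhere among the $\ell_d-2$ others. We can then rearrange each of these, and transfer particles between consecutive ones. It follows that all layered configurations with a given number of particles are connected.

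Framed configurations are layered, and they realize every particle number from $0$ to $m(\ell_d-2)$. Both claims follow.
\end{proof}

\begin{cor}\label{cor:frames}
Frameability is invariant under the reflection of any coordinate. For $d\ge2$, a frameable box stays frameable when a frameable slice is added along one of its faces.
\end{cor}

\begin{proof}
Reflecting the $i$-th coordinate of a framed configuration gives a configuration layered along $e_i$. So does adding a frameable slice orthogonal to $e_i$ to a framed configuration.
\end{proof}

The next step is the usual growth argument from bootstrap percolation \cite{AL}.

\begin{lem}\label{lem:prob}
Let $\pi_d(\ell)$ be the largest probability of not being frameable, among $d$-dimensional boxes with all sides in $\{\ell,\ell+1\}$. Then $\pi_d(\ell)$ decays faster than any power of $\ell$.
\end{lem}

\begin{proof}
For $d=1$, any configuration with two vacancies is frameable. Assume the claim for $d-1$, and choose $m_0$ with $d\sum_{m\ge m_0}\pi_{d-1}(m)\le\frac12$. A cube of side $m+1$ is obtained from a cube of side $m$ by adding $d$ slices with sides in $\{m,m+1\}$. Starting from an empty cube of side $m_0$ and using Corollary \ref{cor:frames}, we see that every larger cube is frameable with probability at least $q^{m_0^d}/2$.

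Let $B$ have sides in $\{\ell,\ell+1\}$, with $\ell$ large, and set $m_1=\lfloor\sqrt\ell\rfloor$. Then $B$ contains $m_1$ disjoint cubes of side $m_1$. One of them is frameable, except with probability $e^{-cm_1}$. Next, consider all $(d-1)$-dimensional boxes in $B$ whose sides are at least $m_1$ and differ by at most $1$. They are all frameable, except with probability $C\ell^{2d}\sup_{m\ge m_1}\pi_{d-1}(m)$. On these two events we can grow the frameable cube to the whole of $B$, one slice at a time, cycling through the directions.
\end{proof}

\subsection{The path}

We start with a crude counting bound, valid for any KCLG.

\begin{lem}\label{lem:count}
Let $Q$ be a box and $\sigma$ a permutation of its sites. Let $E$ be the event that $\eta$ and the permuted configuration $\sigma\eta$ are connected in $Q$. Then, with $C$ depending only on the rates,
\[
\mu\left[\One_E\,(u(\sigma\eta)-u(\eta))^2\right]\le C4^{|Q|}\sum_{b\subset Q}\cD_b(u).
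\]
\end{lem}

\begin{proof}
Fix the configuration outside $Q$. For each $\eta\in E$ choose a self-avoiding legal path to $\sigma\eta$, and apply the Cauchy--Schwarz inequality along it. Each path has at most $2^{|Q|}$ steps, and each transition is used by at most $2^{|Q|}$ paths. All configurations on a path have the same weight, and the nonzero rates are bounded below.
\end{proof}

Fix $\ell\ge3$ and divide $\Z^d$ into blocks $B_z=\ell z+[0,\ell-1]^d$, so that $0,e_i\in B_0$. A block is \emph{good} if it is frameable and \emph{bad} otherwise. Write $\mathbf 1=(1,\dots,1)$, and let $Q_z$ be the union of the $2^d$ blocks indexed by $z+\{0,1\}^d$.

\begin{lem}\label{lem:block}
Suppose that all blocks of $Q_z$, except possibly $B_z$, are good. Then each of the following produces a configuration connected in $Q_z$ to the original one:
\begin{enumerate}
\item exchanging the contents of $B_z$ and $B_{z+\mathbf 1}$;
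\item exchanging two sites of $B_z$.
\end{enumerate}
\end{lem}

\begin{proof}
The frame of $Q_z$ is covered by the frames of its blocks other than $B_{z+\mathbf1}$. So $Q_z$ is frameable whenever these blocks are good. By reflection, it is also frameable whenever the blocks other than $B_z$ are good. Thus $Q_z$ is frameable before and after either operation, and Lemma \ref{lem:frames} applies.
\end{proof}

A bad block can therefore be pushed in the direction $\mathbf1$, much like a particle in the East-type models of \cite{Sha26}. Set $n=\ell^d$, and define
\[
Z=\left\{z\in[0,n+1]^d\setminus\{0\}:B_z\text{ is bad}\right\},\qquad G=\{|Z|\le n\}.
\]

\begin{defn}\label{def:path}
Let $\eta\in G$. By the pigeonhole principle, there is a smallest $s\in[1,n+1]$ such that $Z$ contains no $z$ with $|z|=s$. List the elements of $Z$ with $|z|<s$ as $z_1,\dots,z_m$, by nonincreasing sum of coordinates, breaking ties by a fixed rule. We go from $\eta$ to $\eta^{0,e_i}$ as follows:
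\begin{enumerate}
\item For $j=1,\dots,m$, exchange the contents of $B_{z_j}$ and $B_{z_j+\mathbf1}$.
\item Exchange the sites $0$ and $e_i$.
\item Undo the exchanges of phase 1, in reverse order.
\end{enumerate}
\end{defn}

\begin{lem}\label{lem:path}
Each step joins two configurations which are connected in the corresponding cube, namely $Q_{z_j}$ in phases 1 and 3, and $Q_0$ in phase 2.
\end{lem}

\begin{proof}
The set $z_j+\{0,1\}^d$ is contained in $[0,s]^d\setminus\{0\}$. By induction, just before step $j$ the bad blocks of this region are indexed by $z_h+\mathbf1$ for $h<j$ and by $z_h$ for $h\ge j$.

Within $z_j+\{0,1\}^d$, the sum of coordinates is minimal only at $z_j$ and maximal only at $z_j+\mathbf1$. By our choice of order, this set contains no $z_h$ with $h>j$, and no $z_h+\mathbf1$ with $h<j$. So $B_{z_j}$ is the only bad block of $Q_{z_j}$, and Lemma \ref{lem:block} applies.

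None of the points $z_h+\mathbf1$ lies in $\{0,1\}^d$, so Lemma \ref{lem:block} also allows phase 2. Finally, the cubes $Q_{z_j}$ are disjoint from $B_0$, so phase 1 can be reversed after phase 2.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:models}, part 1]
Once the value of $Z$ is fixed, the path is a deterministic sequence of at most $2n+1$ permutations of sites, each preserving $\mu$. On $G$, the set $Z$ takes at most $(n+2)^{dn}$ values. Lemmas \ref{lem:count} and \ref{lem:path} give
\[
\mu\left[\One_G(\nabla_{0,e_i}u)^2\right]\le C(n+2)^{dn}(2n+1)^2\,4^{2^dn}\sum_{b\subset\Lambda_{(n+2)\ell}}\cD_b(u).
\]
The prefactor and the radius $(n+2)\ell$ are both at most $n^{C_0n}$, for some $C_0=C_0(d)$. On the other hand, by Lemma \ref{lem:prob}, for large $\ell$
\[
\mu[G^c]\le\left((n+2)^d\pi_d(\ell)\right)^{n+1}\le n^{-2\beta C_0n}.
\]
Given a large $R$, take the largest $\ell$ for which $n^{C_0n}\le R$. Then $R\le n^{2C_0n}$, and $G_{i,R}=G$ has the required properties.
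\end{proof}

\section{Noncooperative and one-sided models}\label{sec:other}

\subsection{Part 2 of Proposition \ref{prop:models}}

A model is noncooperative if there are a finite set $\mathcal C$ and an integer $l$ with the following properties \cite[Section 3]{Sha24}. Let $e$ be a unit vector of $\Z^d$, and suppose that $x+\mathcal C$ is empty. Then a fixed sequence of legal exchanges in $x+\Lambda_l$ carries these vacancies to $x+e+\mathcal C$. Another fixed sequence of legal exchanges has the net effect of transposing $x+le$ and $x+(l+1)e$.

Let $R$ be large and $m=R^{1/3}$. Let $G_{i,R}$ be the event that $-je_i+\mathcal C$ is empty for some integer $j\in[m/2,m]$, so that $\mu[G_{i,R}^c]\le e^{-cm}$. Given such a $j$, translate the cluster to $-le_i+\mathcal C$; this does not touch the sites $0$ and $e_i$. Then transpose these two sites, and wind the translations back.

For each $j$ this is a fixed sequence of at most $Cm$ legal exchanges in $\Lambda_R$. By the Cauchy--Schwarz inequality it costs a factor $Cm^2$, and summing over $j$ gives $Cm^3=CR$.\qed

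\subsection{Part 3 of Proposition \ref{prop:models}}

Up to reflection, a one-sided model satisfies $c_{x-1,x}>0$ whenever $x+1,\dots,x+r$ are empty. This is all we need, and we use the path of \cite{Sha26} directly.

Let $L$ be the largest integer with $4^{L+2}\le R$. Let $F$ be the number of particles in $[2,L+1]$, and set $G_{1,R}=\{(r+1)(F+1)\le L\}$. On this event, as long as $[2,r+1]$ is not empty, some particle of $[2,L+1]$ is followed by $r+1$ vacancies within this interval, and we move it one step to the right. The center of mass increases, so eventually $[2,r+1]$ is empty. We then exchange $0$ and $1$ and wind back.

Hence $\eta$ and $\eta^{0,1}$ are connected in $[0,L+1]$, and Lemma \ref{lem:count} gives the second inequality of Definition \ref{def:exchange}. For the first, $\mu[G_{1,R}^c]\le2^L(1-q)^{L/(r+1)-1}$. This is at most $CR^{-\beta}$ as soon as $2(1-q)^{1/(r+1)}\le4^{-\beta}$.\qed

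\section{Upper bound on correlations}\label{sec:upper}

From now on we assume the exchange property. Fix a local function $f$ with $\mu[f]=0$, and write
\[
u_t=P_tf,\qquad V(t)=\|u_t\|^2.
\]
Norms and scalar products of functions on $\Omega$ are those of $L^2(\mu)$. Constants may depend on the model, on $q$ and on $f$.

\begin{prop}\label{prop:upper}
$V(t)\le Ct^{-d/2}$ for all $t>0$.
\end{prop}

As in Nash's argument \cite{Nash}, we treat low and high frequencies separately. Low frequencies contribute little because there are few of them. The work goes into the high frequencies.

\subsection{Preliminaries}

For finite $S\subset\Z^d$ let $h_S=\prod_{x\in S}(\eta(x)-\rho)/\sqrt\chi$. These functions form an orthonormal basis, and we write $\hat u(S)=\ip u{h_S}$. The coefficient of $\nabla_{x,y}u$ at $S$ is $\hat u(S^{x,y})-\hat u(S)$, where $S^{x,y}$ is the image of $S$ under the transposition of $x$ and $y$.

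Let $\partial_xu$ be the change in $u$ when the site $x$ is flipped, and $[u]^2=\sum_x\|\partial_xu\|_\infty^2$. Since the rates are bounded and have finite range, $\|\partial_xu_t\|_\infty\le C\min(1,e^{Ct-|x|})$, see \cite[Theorem I.3.9]{Liggett}. Therefore
\begin{equation}\label{eq:speed}
[u_t]^2\le C(1+t)^d.
\end{equation}

Fourier transforms are denoted by a tilde, and $dk$ is the Lebesgue measure divided by $(2\pi)^d$. The same estimate on $\partial_xu_t$ shows that
\[
\sigma_t(k)=\sum_xe^{ik\cdot x}\ip{\tau_xu_t}{u_t}=\sum_xe^{ik\cdot x}\ip{\tau_xf}{u_{2t}}
\]
is a continuous periodic function. Unless stated otherwise, it is integrated over $[-\pi,\pi]^d$. For finitely supported $a:\Z^d\to\mathbb C$,
\begin{equation}\label{eq:spectral}
\int|\tilde a|^2\sigma_t\,dk=\Big\|P_t\sum_xa(x)\tau_xf\Big\|^2.
\end{equation}
The right-hand side is nonincreasing in $t$. Letting $|\tilde a|^2$ concentrate at a point, we obtain
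\begin{equation}\label{eq:sigma}
0\le\sigma_t\le\sigma_0\le C,\qquad V(t)=\int\sigma_t\,dk.
\end{equation}

\subsection{Long exchanges}

The cost of a single exchange is unbounded, but along a long path these costs average out. Define
\[
\cG_y(u)=\sum_x\|\nabla_{x,x+y}u\|^2.
\]

\begin{lem}\label{lem:long}
For all $L\ge1$, $y\in\Lambda_L$ and bounded $u$,
\[
\cG_y(u)\le CL^2\cD(u)+CL^{-4d-3}[u]^2.
\]
\end{lem}

\begin{proof}
For $b=\{x,x+e_i\}$, let $R_b(\eta)$ be the smallest $R\in\{1,2,4,\dots\}$ such that $\eta(x+\cdot)\in G_{i,R}$. By the exchange property, $\mu[R_b>R]\le CR^{-\beta}$ for all $R\ge1$, and
\begin{equation}\label{eq:weighted}
\sum_b\mu\left[R_b^{-d-2}(\nabla_bu)^2\right]\le C\sum_{R=1,2,4,\dots}R^{-d-2}R^{d+1}\cD(u)\le C\cD(u).
\end{equation}

Fix a shortest lattice path from $0$ to $y\neq0$, and translate it by $x$. Exchange along its edges in order, and then along all but the last one in reverse order. This gives edges $b_1,\dots,b_m$, with $m\le2dL$, and configurations $\eta_0=\eta,\eta_1,\dots,\eta_m=\eta^{x,x+y}$. These exchanges need not be legal. Each $\eta_j$ has law $\mu$. Writing $R_j=R_{b_j}(\eta_{j-1})$,
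\begin{equation}\label{eq:CS}
(\nabla_{x,x+y}u(\eta))^2\le\Big(\sum_jR_j^{d+2}\Big)\sum_jR_j^{-d-2}\left(\nabla_{b_j}u(\eta_{j-1})\right)^2.
\end{equation}

We claim that $\sum_jR_j^{d+2}\le CL$, except with probability $CL^{-4d-3}$. Let $\theta=1/(2d+6)$. The probability that some $R_j$ exceeds $L^\theta$ is at most $CL^{1-\beta\theta}=CL^{-4d-3}$. So it is enough to consider the variables $X_j=\min(R_j,L^\theta)^{d+2}$.

Condition on $\eta(x)$ and $\eta(x+y)$. The means of the $X_j$ remain bounded. Every other occupation variable stays within distance $1$ of its original position, so $X_j$ depends only on sites within distance $L^\theta+1$ of $b_j$. We can thus split the $X_j$ into at most $CL^\theta$ families, each made of at most $CL^{1-\theta}$ independent variables. By Hoeffding's inequality, the sum of a family exceeds its mean by $L^{1-\theta}$ with probability at most
\[
\exp\left(-cL^{1-\theta-2(d+2)\theta}\right)=\exp(-cL^\theta).
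\]
This proves the claim.

On the exceptional event, use $|\nabla_{x,x+y}u|\le\|\partial_xu\|_\infty+\|\partial_{x+y}u\|_\infty$. On its complement, use \eqref{eq:CS}. When we sum over $x$, each edge appears at most $m$ times, and \eqref{eq:weighted} concludes the proof.
\end{proof}

\subsection{Localization}

For a bounded $\zeta:\Z^d\to\R$, define a self-adjoint operator $T_\zeta$ by
\[
T_\zeta1=0,\qquad T_\zeta h_S=\Big(\max_S\zeta\Big)h_S\quad\text{for }S\ne\emptyset.
\]
The next lemma is a version of the cutoff estimate of \cite{JLQY}. It needs no lower bound on the rates.

For each nonempty $S$, choose a point $x_S\in S$ where $\zeta$ is maximal. For each edge $b$, set
\[
\zeta_b=\min_{N_b}\zeta,\qquad\delta_b=\max_{N_b}\zeta-\zeta_b,\qquad m_b(u)=\sum_{S:\,x_S\in N_b}\hat u(S)^2.
\]
Note that each $S$ contributes to $m_b$ for a bounded number of edges $b$.

\begin{lem}\label{lem:T}
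For all $u\in L^2(\mu)$,
\begin{equation}\label{eq:Ta}
\cD(T_\zeta u)\le2\|\zeta\|_\infty^2\cD(u)+C\sup_b\delta_b^2\,\|u\|^2.
\end{equation}
If $\zeta>0$, then the bilinear form associated with $\cD_b$ satisfies
\begin{equation}\label{eq:Tb}
\cD_b(u,T_\zeta u)\ge-C\delta_b^2\,m_b(u)/\zeta_b.
\end{equation}
\end{lem}

\begin{proof}
Let $T^b$ be the operator multiplying $h_S$ by $\max(\zeta_b,\max_{S\setminus N_b}\zeta)$, read as $\zeta_b$ when $S\subset N_b$. It acts only on the sites outside $N_b$, so it commutes with $\sqrt{c_b}\,\nabla_b$. Therefore
\[
\cD_b(T^bu)\le\|\zeta\|_\infty^2\cD_b(u),\qquad\cD_b(u,T^bu)\ge\zeta_b\cD_b(u).
\]

We now compare $T^b$ with $T_\zeta$. If $S$ does not meet $N_b$, then $\nabla_bh_S=0$. If $S$ meets $N_b$ and $x_S\notin N_b$, the two operators agree on $h_S$. If $x_S\in N_b$, their multipliers differ by at most $\delta_b$. Hence $\nabla_bT_\zeta u=\nabla_b(T^bu+v_b)$ for a function $v_b$ with
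\[
\cD_b(v_b)\le C\|v_b\|^2\le C\delta_b^2m_b(u).
\]
Summing over $b$ gives \eqref{eq:Ta}. For \eqref{eq:Tb}, use $\zeta_b\cD_b(u)+\cD_b(u,v_b)\ge-\cD_b(v_b)/4\zeta_b$.
\end{proof}

\begin{cor}\label{cor:M}
Let $M(t)=\sum_{S\neq\emptyset}\left(1+\max_{x\in S}|x|\right)^{2d}\hat u_t(S)^2$. Then
\[
M(t)^{1/d}\le C+C\int_0^tV(s)^{1/d}\,ds.
\]
\end{cor}

\begin{proof}
Take $\zeta(x)=\min(1+|x|,K)^{2d}$ with $K\ge1$, and let $M_K(t)=\ip{u_t}{T_\zeta u_t}$. The operator $T_\zeta$ preserves local functions, which form a core. By \eqref{eq:Ta}, it preserves the domain of $\cD$.

For $x\in N_b$ we have $\delta_b^2/\zeta_b\le C\zeta(x)^{1-1/d}$, uniformly in $K$. So by \eqref{eq:Tb} and H\"older's inequality,
\[
M_K'(t)=-2\cD(u_t,T_\zeta u_t)\le C\sum_{S\ne\emptyset}\zeta(x_S)^{1-1/d}\hat u_t(S)^2\le CM_K(t)^{1-1/d}V(t)^{1/d}.
\]
Integrate, and let $K\to\infty$.
\end{proof}

\subsection{High frequencies}

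Fix $t\ge1$ and set $\ell=t^{2/5}$. For $n\ge1$ define a symmetric function on $(\Z^d)^n$ by
\[
U_n(x_1,\dots,x_n)=\hat u_t(\{x_1,\dots,x_n\})/\sqrt{n!}
\]
when the $x_j$ are distinct, and $U_n=0$ otherwise. Then $\sum_n\|U_n\|_{\ell^2}^2=V(t)$. Since $\tau_x$ shifts all $n$ points together, $\sigma_t\,dk$ is the sum over $n$ of the images of $|\tilde U_n|^2dk_1\cdots dk_n$ under the map $k_1+\dots+k_n$ modulo $2\pi$.

\begin{lem}\label{lem:high}
Let $A\ge1$, and suppose that $V(s)\le As^{-d/2}$ for all $s\in(0,t]$. Then, for $1\le K\le t^{1/30}$ and with $C$ independent of $A$, $K$ and $t$,
\begin{gather}
\cD(u_t)\le CAt^{-d/2-1},\qquad M(t)\le CAt^{d/2},\label{eq:energy}\\
\sum_{|S|>K^3}\hat u_t(S)^2\le CAK^{-1}t^{-d/2},\label{eq:degree}\\
\sum_{n\le t^{1/10}}\int\sum_{j=1}^n\min(\ell^{-2},|k_j|^2)\,|\tilde U_n|^2\,dk_1\cdots dk_n\le CAt^{-d/2-1},\label{eq:smooth}\\
\int_{|k|>K^2/\sqrt t}\sigma_t\,dk\le CAK^{-1}t^{-d/2}.\label{eq:tail}
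\end{gather}
\end{lem}

\begin{proof}
By the spectral theorem $\cD(u_t)\le V(t/2)/t$. Together with Corollary \ref{cor:M}, this gives \eqref{eq:energy}. Lemma \ref{lem:long} and \eqref{eq:speed} then yield
\begin{equation}\label{eq:Gy}
\cG_y(u_t)\le CAL^2t^{-d/2-1}\qquad\text{for }L\ge\ell,\ y\in\Lambda_L,
\end{equation}
because $\ell^{-4d-3}t^d=t^{-(3d+6)/5}\le t^{-d/2-1}$.

For \eqref{eq:degree}, let $L=\lceil K\sqrt t\,\rceil$. The sets not contained in $\Lambda_L$ contribute at most $M(t)L^{-2d}\le CAK^{-2d}t^{-d/2}$. For the other sets, take $y=(2L+1)e_1$. If $x\in S\subset\Lambda_L$, then $S^{x,x+y}$ has exactly one point outside $\Lambda_L$, so it determines the pair $(S,x)$. Comparing $\hat u_t(S)$ with $\hat u_t(S^{x,x+y})$ and summing over these pairs,
\[
\sum_{S\subset\Lambda_L}|S|\,\hat u_t(S)^2\le2\cG_y(u_t)+2V(t)\le CAK^2t^{-d/2}.
\]
Markov's inequality gives \eqref{eq:degree}.

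For \eqref{eq:smooth}, consider the sum over $n\le t^{1/10}$ of
\[
\frac1{|\Lambda_\ell|}\sum_{y\in\Lambda_\ell}\sum_{j=1}^n\sum_{x_1,\dots,x_n}\big(U_n(\dots,x_j+y,\dots)-U_n(\dots,x_j,\dots)\big)^2.
\]
The average of $|e^{ik\cdot y}-1|^2$ over $y\in\Lambda_\ell$ is at least $c\min(1,\ell^2|k|^2)$. So this sum is at least $c\ell^2$ times the left-hand side of \eqref{eq:smooth}.

To bound it from above, note that the terms where both tuples have distinct entries add up to at most $\max_{y\in\Lambda_\ell}\cG_y(u_t)$. In any other nonzero term, exactly one of the two tuples has distinct entries, and $y$ is the difference between two of them. These terms contribute at most $2n^2\|U_n\|_{\ell^2}^2/|\Lambda_\ell|$ for each $n$. Since $n^2\ell^{-d}\le t^{-1/5}=\ell^2/t$, the bound \eqref{eq:smooth} follows from \eqref{eq:Gy}.

Finally, in \eqref{eq:tail} the contribution of $n>K^3$ is bounded by \eqref{eq:degree}. If $n\le K^3\le t^{1/10}$ and $|k_1+\dots+k_n|>K^2/\sqrt t$, then $\sum_j|k_j|^2\ge K/t$. Since also $\ell^{-2}\ge K/t$, we have $\sum_j\min(\ell^{-2},|k_j|^2)\ge K/t$, and we conclude by \eqref{eq:smooth}.
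\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:upper}]
Fix $T$, and let $A=\max(1,\sup_{t\le T}t^{d/2}V(t))$, which is finite. For $K^{30}\le t\le T$, equations \eqref{eq:sigma} and \eqref{eq:tail} give
\[
t^{d/2}V(t)\le CK^{2d}+CA/K.
\]
For $t\le K^{30}$, the left-hand side is at most $CK^{15d}$. Choosing $K$ with $C/K\le\frac12$, we get a bound on $A$ which does not depend on $T$.
\end{proof}

Consequently \eqref{eq:energy}--\eqref{eq:tail} hold for all $t\ge1$, with $A$ a constant.

\section{Proof of Theorem \ref{thm:general}}\label{sec:limit}

\subsection{Preparation}

We split $u_t$ into a slowly varying part and a small remainder.

\begin{lem}\label{lem:split}
For $t\ge1$ we can write $u_t=v_t+w_t$, with both terms of mean zero, so that as $t\to\infty$:
\begin{enumerate}
\item $\|w_t\|^2=o(t^{-d/2})$ and $\cD(w_t)\le Ct^{-d/2-1}$.
\item For every fixed set $S$ with $|S|\ge2$ and every fixed edge $b$,
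\[
\sum_x\hat v_t(x+S)^2=o(t^{-d/2}),\qquad\sum_x\left(\hat v_t(x+S^b)-\hat v_t(x+S)\right)^2=o(t^{-d/2-1}).
\]
\end{enumerate}
\end{lem}

\begin{proof}
Let $W_n$ be obtained from $U_n$ by restricting its Fourier transform to $\{\max_j|k_j|\le1/\ell\}$. It is real and symmetric. For $1\le n\le t^{1/10}$ and distinct $x_j$, set
\[
\hat v_t(\{x_1,\dots,x_n\})=\sqrt{n!}\,W_n(x_1,\dots,x_n),
\]
and let all other coefficients vanish. By \eqref{eq:smooth}, and \eqref{eq:degree} with $K=t^{1/30}$,
\[
\|w_t\|^2\le C(\ell^2/t+t^{-1/30})\,t^{-d/2}.
\]
Again by \eqref{eq:smooth}, the squared $\ell^2$ norms of the discrete partial derivatives of these $W_n$ sum to at most $Ct^{-d/2-1}$. Hence $\cD(v_t)\le C\sum_b\|\nabla_bv_t\|^2\le Ct^{-d/2-1}$, and (1) follows from \eqref{eq:energy}.

For (2), let $\Psi$ be any function on $(\Z^d)^n$ whose Fourier transform is supported in $\{\max_j|k_j|\le1/\ell\}$. Apply Fourier inversion and the Cauchy--Schwarz inequality in the last $n-1$ variables. For all $z_1,\dots,z_n$ this gives
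\[
\sum_x\Psi(x+z_1,\dots,x+z_n)^2\le\sum_{x_1}\sup_{x_2,\dots,x_n}\Psi(x_1,\dots,x_n)^2\le(C\ell^{-d})^{n-1}\|\Psi\|_{\ell^2}^2.
\]
Use this with $n=|S|$, for $W_n$ and for its discrete partial derivatives.
\end{proof}

As a first consequence, only the density matters at leading order.

\begin{lem}\label{lem:BG}
If $\dot f=0$, then $V(t)=o(t^{-d/2})$.
\end{lem}

\begin{proof}
Let $N=\sqrt t$. By \eqref{eq:tail}, it suffices to show that $\int_{|k|\le K^2}\sigma_t(k/N)\,dk\to0$ for each fixed $K$. Choose $\varphi\in C_c^\infty(\R^d)$ with $\tilde\varphi\ge0$ everywhere and $\tilde\varphi\ge1$ on $\{|k|\le K^2\}$. The integral is then at most
\[
\int_{\R^d}\tilde\varphi(k)\sigma_t(k/N)\,dk=\ip F{u_{2t}},\qquad\text{where }F=\sum_x\varphi(x/N)\tau_xf.
\]
Since $\|F\|\le CN^{d/2}$, we have $\ip F{w_{2t}}\to0$.

It remains to consider $\ip F{v_{2t}}$. The coefficients of $F$ on singletons are $O(1/N)$, because $\sum_x\hat f(\{x\})=\sqrt\chi\dot f=0$. So singletons contribute $O(1/N)$. Each of the finitely many larger sets in the expansion of $f$ contributes $o(1)$, by Lemma \ref{lem:split}(2) and the Cauchy--Schwarz inequality.
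\end{proof}

In the next two subsections $f=\eta(0)-\rho$. For $\varphi\in C_c^\infty(\R^d)$ and large $N$, let
\[
Y_N(\varphi)=\sum_x\varphi(x/N)(\eta(x)-\rho),\qquad m_N(s,\varphi)=\ip{Y_N(\varphi)}{u_{N^2s}}.
\]
We will show that $m_N$ solves the heat equation in the limit.

\subsection{The test flow}

As in the non-gradient method (see \cite[Chapter 7]{KL}), we use almost minimizers in \eqref{eq:GK}. Lemmas \ref{lem:T} and \ref{lem:split} will replace the classification of closed forms on which that method relies.

On $d$-tuples of functions consider the scalar product
\[
(\xi,\xi')_c=\tfrac12\sum_i\mu[c_{0,e_i}\xi_i\xi_i'].
\]
For a local function $g$, let $\Gamma g$ be the tuple $(\sum_x\nabla_{0,e_i}\tau_xg)_i$. Let $\omega^j$ be the tuple $(\delta_{ij}(\eta(0)-\eta(e_i)))_i$, and let $\bar\xi^j$ be its projection on the orthogonal complement of all the $\Gamma g$. Then \eqref{eq:GK} says that
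\[
\chi D_{ij}=(\bar\xi^i,\bar\xi^j)_c=(\omega^i,\bar\xi^j)_c.
\]

Fix $\eps>0$. Choose local functions $g_j$ of mean zero such that $\xi^j=\omega^j+\Gamma g_j$ is within distance $\eps$ of $\bar\xi^j$. Our test flow is $J_i^j=\frac12c_{0,e_i}\xi^j_i$, and we pair it with a function $w$ through
\[
\cB_j(\zeta,w)=\sum_{x,i}\zeta(x)\ip{\tau_xJ^j_i}{\nabla_{x,x+e_i}w}.
\]

The flow has two properties. First, its mean current is almost given by $D$:
\begin{equation}\label{eq:current}
\mu\left[J^j_i(\eta(0)-\eta(e_i))\right]=(\omega^i,\xi^j)_c=\chi D_{ij}+O(\eps).
\end{equation}
Second, the sum of its translates is almost divergence free: if $w$ depends only on $\Lambda_L$, with $L\ge1$, then
\begin{equation}\label{eq:div}
|\cB_j(1,w)|=|(\xi^j-\bar\xi^j,\Gamma w)_c|\le C\eps L^{d/2}\cD(w)^{1/2}.
\end{equation}
The last step holds because each component of $\Gamma w$ has at most $CL^d$ nonzero terms. The constants in \eqref{eq:current} and \eqref{eq:div} do not depend on the functions $g_j$.

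\begin{lem}\label{lem:flow}
Let $\psi\in C_c^\infty(\R^d)$, $\zeta=\psi(\cdot/N)$ and $0<s_1<s_2$. Uniformly in $s\in[s_1,s_2]$,
\[
N\cB_j(\zeta,u_{N^2s})=-\sum_iD_{ij}\,m_N(s,\partial_i\psi)+O(\eps)+o(1).
\]
Here $o(1)$ refers to $N\to\infty$ with $\eps$ fixed, and the constant in $O(\eps)$ does not depend on $\eps$ or $N$.
\end{lem}

\begin{proof}
Write $u_{N^2s}=v+w$ as in Lemma \ref{lem:split}. We treat the two terms separately.

We start with $w$. Since $\zeta=\min(\zeta,0)-\min(-\zeta,0)$, we may assume here that $\zeta$ is nonpositive, bounded, $(C/N)$-Lipschitz and supported in $\Lambda_{CN}$. Then $T_\zeta h_S=0$ unless $S\subset\Lambda_{CN}$, so $T_\zeta w$ depends only on $\Lambda_{CN}$. By \eqref{eq:div} and \eqref{eq:Ta},
\[
|\cB_j(1,T_\zeta w)|\le C\eps N^{d/2}\left(\cD(w)+N^{-2}\|w\|^2\right)^{1/2}\le C\eps/N.
\]
Let $H=\sum_i\nabla_{0,e_i}J_i^j$, a local function of mean zero. Both $\nabla_b$ and $T_\zeta$ are self-adjoint, so
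\[
\cB_j(\zeta,w)-\cB_j(1,T_\zeta w)=\sum_{S\ne\emptyset}\hat H(S)\sum_x\Big(\zeta(x)-\max_{x+S}\zeta\Big)\hat w(x+S).
\]
Only finitely many $S$ appear. For each of them the bracket is at most $C_\eps/N$ in absolute value, and it vanishes for all but $C_\eps N^d$ values of $x$. The difference is thus bounded by $C_\eps N^{d/2-1}\|w\|=o(1/N)$. We have shown that $N\cB_j(\zeta,w)=O(\eps)+o(1)$.

We turn to $v$. With $b=\{0,e_i\}$,
\[
\ip{\tau_xJ_i^j}{\nabla_{x+b}v}=\sum_S\hat J^j_i(S)\left(\hat v(x+S^b)-\hat v(x+S)\right).
\]
By Lemma \ref{lem:split}(2), the sets with $|S|\ge2$ contribute $o(1/N)$ to $\cB_j(\zeta,v)$. So we may replace $v$ by its linear part $\sum_x\bar v(x)(\eta(x)-\rho)$. Its gradient along $\{x,x+e_i\}$ is $(\bar v(x+e_i)-\bar v(x))(\eta(x)-\eta(x+e_i))$. By \eqref{eq:current},
\[
N\cB_j(\zeta,v)=\sum_i(\chi D_{ij}+O(\eps))\,N\sum_x\zeta(x)\left(\bar v(x+e_i)-\bar v(x)\right)+o(1).
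\]
Note that $\sum_{x\in\Lambda_{CN}}|\bar v(x)|\le CN^{d/2}\|v\|\le C$. Summing by parts,
\[
\chi N\sum_x\zeta(x)\left(\bar v(x+e_i)-\bar v(x)\right)=-\ip{Y_N(\partial_i\psi)}{v}+O(1/N).
\]
The right-hand side is bounded. It equals $-m_N(s,\partial_i\psi)+o(1)$, since $\|w\|=o(N^{-d/2})$.
\end{proof}

\subsection{The heat equation}

Let $S(x,t)=\cov(\eta(x),P_t\eta(0))$, and let
\[
\gamma_t(k)=\sum_xe^{ik\cdot x}S(x,t)=\sigma_{t/2}(k).
\]

\begin{lem}\label{lem:heat}
As $t\to\infty$, $\gamma_t(k/\sqrt t)\to\chi e^{-k\cdot Dk}$ locally uniformly in $k\in\R^d$.
\end{lem}

\begin{proof}
For $\varphi\in C_c^\infty(\R^d)$, define the corrected field
\[
Y=Y_N(\varphi)+\frac1N\sum_{x,j}\partial_j\varphi(x/N)\,\tau_xg_j.
\]
By Taylor's formula,
\[
\nabla_{x,x+e_i}Y=\frac1N\sum_j\partial_j\varphi(x/N)\,\tau_x\xi_i^j+O_\eps(N^{-2}),
\]
and the error vanishes for all but $O_\eps(N^d)$ edges. Let $s\in[s_1,s_2]\subset(0,\infty)$. By \eqref{eq:energy} and Lemma \ref{lem:flow},
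\begin{align*}
\frac d{ds}\ip Y{u_{N^2s}}=-N^2\cD(Y,u_{N^2s})&=-N\sum_j\cB_j\left(\partial_j\varphi(\cdot/N),u_{N^2s}\right)+o(1)\\
&=m_N(s,\operatorname{div}(D\nabla\varphi))+O(\eps)+o(1).
\end{align*}
Moreover $\|Y-Y_N(\varphi)\|\le C_\eps N^{d/2-1}$, so $\ip Y{u_{N^2s}}=m_N(s,\varphi)+o(1)$. We integrate in $s$. Since $\eps$ is arbitrary,
\begin{equation}\label{eq:weak}
m_N(s_2,\varphi)-m_N(s_1,\varphi)-\int_{s_1}^{s_2}m_N(s,\operatorname{div}(D\nabla\varphi))\,ds\xrightarrow{N\to\infty}0.
\end{equation}

Next we check compactness. The function $F=\sum_xa(x)\tau_xf$ satisfies $\cD(F)\le C\int|k|^2|\tilde a|^2dk$, and $\|P_{t/2}F\|^2$ is Lipschitz in $t$ with constant $\cD(F)$. So \eqref{eq:spectral} gives
\begin{equation}\label{eq:lip}
|\gamma_t(k)-\gamma_{t'}(k)|\le C|t-t'|\,|k|^2.
\end{equation}
For $t\ge1$, Proposition \ref{prop:upper} and the bound on $M(t)$ give
\[
\sum_x(1+|x|/\sqrt t)^{2d}S(x,t)^2\le Ct^{-d/2}.
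\]
By the Cauchy--Schwarz inequality $\sum_x(|x|/\sqrt t)^{1/4}|S(x,t)|\le C$, and therefore
\[
|\gamma_t(k)-\gamma_t(k')|\le C\big(\sqrt t\,|k-k'|\big)^{1/4}.
\]

The functions $(s,k)\mapsto\gamma_{N^2s}(k/N)$ are thus uniformly bounded, and equicontinuous on compact subsets of $(0,\infty)\times\R^d$. Let $\gamma(s,k)$ be a subsequential limit. Since $m_N(s,\varphi)=\int_{\R^d}\tilde\varphi(k)\gamma_{N^2s}(k/N)\,dk$, equation \eqref{eq:weak} becomes
\[
\int_{\R^d}\tilde\varphi(k)\Big(\gamma(s_2,k)-\gamma(s_1,k)+k\cdot Dk\int_{s_1}^{s_2}\gamma(s,k)\,ds\Big)dk=0.
\]
The bracket is continuous and grows at most polynomially, so it vanishes identically. By \eqref{eq:lip} and $\gamma_0=\chi$, we have $\gamma(s,k)\to\chi$ as $s\to0$. Hence $\gamma(s,k)=\chi e^{-sk\cdot Dk}$.
\end{proof}

\subsection{Conclusion}

By Proposition \ref{prop:upper}, the integral of $\gamma_t(k/\sqrt t)\ge0$ over $\{|k|\le\pi\sqrt t\}$ is bounded in $t$. Lemma \ref{lem:heat} then shows that $e^{-k\cdot Dk}$ is integrable, so $D$ is positive definite.

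By \eqref{eq:tail} and Lemma \ref{lem:heat}, the functions $\gamma_t(k/\sqrt t)\One_{|k|\le\pi\sqrt t}$ converge to $\chi e^{-k\cdot Dk}$ in $L^1(\R^d)$. Fourier inversion gives
\[
\sup_x|S(x,t)-\chi p_t(x)|=o(t^{-d/2}).
\]

Finally, let $f$ and $g$ be local functions, which we may take of mean zero. Then
\[
\cov(\tau_xg,P_tf)=\ip{\tau_xP_{t/2}g}{P_{t/2}f}.
\]
By Proposition \ref{prop:upper}, both factors have norm $O(t^{-d/4})$. By Lemma \ref{lem:BG}, replacing $f$ with $\dot f(\eta(0)-\rho)$ and $g$ with $\dot g(\eta(0)-\rho)$ changes them by $o(t^{-d/4})$ in norm. So $\cov(\tau_xg,P_tf)=\dot f\dot g\,S(x,t)+o(t^{-d/2})$ uniformly in $x$, which proves \eqref{eq:main}.\qed

\section{Remark on the scope of the result}\label{sec:remark}

Sections \ref{sec:upper} and \ref{sec:limit} do not use monotonicity, and the exchange property is trivial when the rates are bounded below. So \eqref{eq:main} also holds for nondegenerate non-gradient exclusion processes that are reversible with respect to product measures, the setting of \cite{GY}.

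On the other hand, our result concerns a fixed density, and we give no rate for the error in \eqref{eq:main}. In particular, we do not estimate the time after which the diffusive tail dominates. For the KA model this time should diverge very fast as $q\to0$, and it would be interesting to compare it with the time scales found in \cite{MST,Sha23}.

\end{document}
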